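\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\dv}{div}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\numberwithin{equation}{section}

\begin{document}

\title{On the existence and the shape of highest waves for a Bernoulli free boundary problem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the one-phase Bernoulli problem with gravity in $\RR^N$. For every $N$ we construct a continuum of non-flat solutions, periodic in all horizontal directions, which leads from a flat state to a highest wave with isolated stagnation points. We also construct axisymmetric solitary waves for every possible crest speed, including zero. We then prove the analogue of Stokes' conjecture: the crest of the highest wave is a circular cone of universal aperture. This holds in every dimension for the solitary waves, and for $N\le 8$ for the periodic ones, although these have only the symmetry of a cube. For $N=3$ the aperture is about $136.3^\circ$.
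\end{abstract}

\section{Introduction}

The one-phase Bernoulli problem asks for a nonnegative function $u$ which is harmonic in $\{u>0\}$ and satisfies $|\nabla u|=Q$ on $\partial\{u>0\}$. When $Q$ is smooth and positive, the regularity theory for energy minimizers begun by Alt and Caffarelli \cite{AC} has reached a sharp form: after \cite{We,DJ1,JS}, the recent preprint \cite{OAI} shows that singular free boundaries first occur in dimension seven.

The picture changes when $Q$ may vanish. The model case is
\begin{equation}\label{pb0}
\left\{
\begin{array}{rll}
\Delta u=&0&\text{ in }\{x_N>0\}\cap\{u>0\},\\
|\nabla u|=&(h-x_N)_+^b&\text{ on }\{x_N>0\}\cap\partial\{u>0\},\\
u=&m&\text{ on }\{x_N=0\},
\end{array}
\right.
\end{equation}
with $b,m,h>0$. The associated functional is
\[
\J_h(u)\coloneqq\int\big(|\nabla u|^2+\chi_{\{u>0\}}(h-x_N)_+^{2b}\big)\,dx .
\]
Gravity corresponds to $b=1/2$. If in addition $N=2$, then $u$ is the stream function of a steady water wave. In that case regular periodic waves of large amplitude were obtained by Krasovski\u{\i} \cite{Kr} and by Keady and Norbury \cite{KN}. Highest waves, whose surface reaches the level $x_N=h$, were obtained by Toland \cite{To} and McLeod \cite{Mc}, and solitary waves by Amick and Toland \cite{AT}. Stokes' conjecture that the crest of a highest wave is a corner of $120^\circ$ was proved by Amick, Fraenkel and Toland \cite{AFT} and by Plotnikov \cite{Pl}. These works rely on conformal mapping.

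A local theory in the physical variables was developed by Varvaruca and Weiss \cite{VW}. Much of it holds in $\RR^N$, but the crest is identified only for $N=2$. More recently, Du, Pu and Yang \cite{DPY} excluded cusps in all dimensions under a gradient bound. These results concern a solution which is assumed to be given.

With a view to existence, Arama and Leoni \cite{AL} studied minimizers of $\J_h$ and found that periodic global minimizers are flat. Gravina and Leoni \cite{GL} obtained non-flat minimizers for all $N$ and $b$ by requiring $u$ to vanish on part of the walls of the period cell. They left open whether their construction ever produces a regular wave, or a highest wave, which solves \eqref{pb0} across the walls. For $N=2$, Kriventsov and Weiss \cite{KW} have found non-flat critical points by a mountain pass argument, without determining their amplitude. To our knowledge, for $N\ge3$ the only highest waves known are the planar ones, extended trivially in the remaining variables.

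In this paper we show that waves which depend on all the variables exist in every dimension, up to and including a highest wave, and we determine the shape of the crest. Throughout,
\[
N\ge2,\qquad 0<b<1,\qquad n\coloneqq N-1,\qquad \beta\coloneqq b+1,
\]
and $c,C,L$ denote positive constants which depend only on $N$ and $b$. We use the depth $z\coloneqq h-x_N$ as vertical coordinate and write $x=(x',z)$. A \emph{wave} consists of a number $h$, a Lipschitz function $w\colon\RR^n\to[0,h)$ which is smooth in $\{w>0\}$, and a bounded function $u\in C^1(\overline D)$ such that
\begin{equation}\label{pb}
\left\{
\begin{array}{ll}
\Delta u=0&\text{ in }D\coloneqq\{w(x')<z<h\},\\
u=0,\quad|\nabla u|=z^b&\text{ on }\Gamma\coloneqq\{z=w(x')\},\\
u=m&\text{ on }\Sigma\coloneqq\{z=h\}.
\end{array}
\right.
\end{equation}
We extend $u$ by zero to $\{z<w\}$. The wave is \emph{flat} if $w$ is constant, \emph{regular} if $\inf w>0$, and a \emph{highest wave} if $w$ vanishes somewhere. The points of $\Gamma\cap\{z=0\}$ are the \emph{stagnation points}. If $d=\min w$, then $d^b$ is the speed at the crest. We set
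\[
h^\#\coloneqq\beta\, b^{-b/\beta}m^{1/\beta},\qquad d^\#\coloneqq(bm)^{1/\beta}.
\]
The first of these numbers is the threshold $h^\#$ of \cite{GL}.

\begin{thm}[Existence of periodic waves up to the highest]\label{periodic}
Given $m,\la>0$, let $k\coloneqq2\pi/\la$ and let $d_\la$ be the unique positive root of $k\coth(kmd^{-b})=b/d$. For every $d\in[0,d_\la)$ there is a non-flat wave with $h\ge h^\#$ and $w(0)=\min w=d$, which has the following properties:
\begin{itemize}
\item[$(i)$] $w$ is $\la$-periodic and even in each variable, invariant under permutations of the variables, and nondecreasing in each $x_i\in[0,\la/2]$;
\item[$(ii)$] $|\nabla u|\le z^b$, $|\nabla w|\le L$, and $w(x')\ge c\min\{|x'|,h\}$ for $x'\in[-\la/2,\la/2]^n$;
\item[$(iii)$] if $d=0$, the set of stagnation points is $\la\ZZ^n\times\{0\}$, the free boundary is analytic elsewhere, and
\[
c\,m\le h\min\{h,\la\}^b\le C\,m.
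\]
\end{itemize}
The waves with $d>0$ belong to a connected set of regular waves which contains the flat wave $w\equiv d_\la$, and the highest wave is a uniform limit of elements of this set.
\end{thm}

For $\la\ge m^{1/\beta}$, property $(iii)$ gives $h\sim m^{1/\beta}$, which is the scaling found in \cite{GL} for the critical height of minimizers.

To describe the crest, let $\omega$ be the angle between $x$ and the positive $z$-axis, and let $G$ be the solution of
\[
G''+(N-2)\cot\omega\;G'+\beta(\beta+N-2)G=0,\qquad G(0)=1,\quad G'(0)=0.
\]
Since $\beta>1$, comparison with $\cos\omega$ shows that $G$ has a first zero $\omega_0\in(0,\pi/2)$. Define
\begin{equation}\label{cone}
U_*(x)\coloneqq\frac{(\cos\omega_0)^b}{|G'(\omega_0)|}\,|x|^\beta G(\omega)\quad\text{if }\omega<\omega_0,\qquad U_*(x)\coloneqq0\quad\text{otherwise}.
\end{equation}
For $N=2$ and $b=1/2$ this is Stokes' corner flow. For $N=3$ and $b=1/2$ we have $G=P_{3/2}(\cos\omega)$, where $P_{3/2}$ is the Legendre function, and $2\omega_0\approx136.3^\circ$.

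\begin{thm}[Shape of the crest]\label{crest}
Assume that $N+2b\le9$; for $b=1/2$ this means $N\le8$. Then the highest wave of Theorem \ref{periodic} satisfies
\begin{equation}\label{asym}
\lim_{r\to0^+}\frac{u(rx)}{r^\beta}=U_*(x)\ \text{ locally uniformly in }\RR^N,\qquad
\lim_{x'\to0}\Big|\nabla w(x')-\cot\omega_0\,\frac{x'}{|x'|}\Big|=0 .
\end{equation}
\end{thm}

Thus, whatever the period, the lattice has no effect on the crest to leading order. In the plane such a statement reduces, after blow-up, to an ordinary differential equation. For $N\ge3$ the blow-up solves an overdetermined problem on an unknown domain of the sphere, and one has to prove that this domain is a cap.

By an \emph{axisymmetric solitary wave} we mean a non-flat wave for which $w$ is a nondecreasing function of $|x'|$ whose limit $w_\infty$ is a flat wave, that is, $w_\infty^b(h-w_\infty)=m$.

\begin{thm}[Existence of solitary waves]\label{solitary}
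Given $m>0$ and $d\ge0$, an axisymmetric solitary wave with $w(0)=d$ exists, for some $h$, if and only if $d<d^\#$. It can be chosen so that
\[
h^\#\le h\le Cm^{1/\beta},\qquad w_\infty\ge d^\#,\qquad|\nabla w|\le L,\qquad w(x')\ge c\min\{|x'|,h\}.
\]
For $d=0$ this wave satisfies \eqref{asym}, in every dimension $N$.
\end{thm}

\begin{rmk}
The results are new for $N\ge3$; for $N=2$ and $b=1/2$ they recover classical ones. For $N\ge3$, \eqref{pb} is the scalar problem studied in \cite{VW,GL,DPY}, and not the Euler system. For $N=3$ and $b=1/2$, with $z$ pointing upward, it describes a conducting liquid at rest below a flat electrode, without surface tension. The highest waves are then equilibria with conical dimples.
\end{rmk}

We use continuation rather than minimization. The proofs rest on three estimates. The first is a universal bound on the slope, which we obtain from a maximum principle for $zu_z-u$. The second is the linear lower bound on $w$, which keeps the limit of the continuum from degenerating and isolates its stagnation points. It holds because a monotone wave is stable in half of the period cell. The same stability gives a sign to the derivatives of $u$ along the rotations about the crest and about the trough. These signs enter the third estimate, in which we test a blow-up with a deformation that preserves the Gaussian measure and find that its angular derivative vanishes.

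The paper is organized as follows. Section \ref{bgr} lists the known results that we use. Section \ref{slopesec} contains the estimates valid for all regular waves, and Section \ref{monsec} those for monotone waves. Theorem \ref{periodic} and the existence part of Theorem \ref{solitary} are proved in Section \ref{exsec}. The crest is studied in Section \ref{crestsec}.

\section{Background results}\label{bgr}

The first result is due to De Silva \cite[Theorems 1.1 and 1.2]{DS} and extends a theorem of Caffarelli \cite{Ca}.

\begin{thm}\label{desilva}
Let $v\ge0$ be a viscosity solution in $B_1$ of
\[
a^{ij}\partial_{ij}v=0\ \text{ in }\{v>0\},\qquad|\nabla v|=Q\ \text{ on }\partial\{v>0\},
\]
where $a^{ij}$ and $Q$ are H\"older continuous, $a^{ij}(0)=\delta^{ij}$, $Q(0)=1$, and $0\in\partial\{v>0\}$.
\begin{itemize}
\item[$(i)$] There is a universal $\bar\e>0$ such that, if $(x_N-\bar\e)_+\le v\le(x_N+\bar\e)_+$ and the H\"older seminorms of $a^{ij}$ and $Q$ are at most $\bar\e$, then the free boundary is a $C^{1,\alpha}$ graph in $B_{1/2}$, with a universal bound.
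\item[$(ii)$] If the free boundary is a Lipschitz graph near $0$, then it is of class $C^{1,\alpha}$ near $0$.
\end{itemize}
\end{thm}

We shall also use this theorem, in its standard Riemannian form, when the Laplacian and the length of the gradient refer to a smooth metric. In harmonic coordinates the equation is $g^{ij}\partial_{ij}v=0$. The improvement of flatness in \cite{DS} uses the free boundary condition only through the viscosity inequalities $1-\e^2\le|\nabla v|\le1+\e^2$, and these hold as soon as $Q$ and the metric have oscillation at most a small multiple of $\e^2$.

If the metric and $Q>0$ are analytic, the hodograph method of Kinderlehrer and Nirenberg \cite{KiN} and Schauder theory show that a $C^{1,\alpha}$ free boundary is analytic, and give local bounds for all derivatives.

Next we recall Serrin's corner lemma (see \cite{Se} and \cite[Lemma S]{GNN}).

\begin{lem}\label{serrin}
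Suppose that near a point $x_0$ a domain in a Riemannian manifold is bounded by two smooth hypersurfaces which pass through $x_0$ and meet orthogonally. Let $\varphi$ be positive and harmonic in the domain, of class $C^2$ up to the boundary, and zero at $x_0$. Then the first and second derivatives of $\varphi$ do not all vanish at $x_0$.
\end{lem}

The last result combines the theorem of Crandall and Rabinowitz \cite{CR} with its global version for Fredholm maps (see \cite{PR} and \cite[Theorem 4.3]{SW}).

\begin{thm}\label{bif}
Let $X,Y$ be Banach spaces, let $\mathcal O\subset\RR\times X$ be open, and let $\F\colon\mathcal O\to Y$ be smooth, with $\F(\delta,0)=0$ whenever $(\delta,0)\in\mathcal O$. Assume that $D_y\F$ is Fredholm of index zero at every zero of $\F$. Assume also that the kernel of $D_y\F(\delta_0,0)$ is spanned by $y_0\ne0$ and that $\partial_\delta D_y\F(\delta_0,0)y_0$ is not in its range. Let $\mathcal S$ be the closure in $\mathcal O$ of $\{\F(\delta,y)=0,\ y\ne0\}$. Then:
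\begin{itemize}
\item[$(i)$] near $(\delta_0,0)$ the set $\mathcal S$ is a continuous curve $s\mapsto(\delta(s),sy_0+o(s))$;
\item[$(ii)$] the component of $\mathcal S$ through $(\delta_0,0)$ either is not compact or contains a point $(\delta,0)$ with $\delta\ne\delta_0$.
\end{itemize}
\end{thm}

In \cite{SW} the domain is connected and the Fredholm property is assumed throughout. Since this property is open, one reduces to that case by shrinking $\mathcal O$.

\section{A priori estimates for regular waves}\label{slopesec}

To treat periodic and solitary waves together, we pose \eqref{pb} on $M\times\RR$ with the product metric. Here $M$ is either the torus $(\RR/\la\ZZ)^n$ or, if $n\ge2$, the round $n$-sphere whose great circles have length $\la$. Solitary waves will be obtained by letting $\la\to\infty$.

In this section $(h,w,u)$ is a regular wave on $M$. By the maximum principle and Hopf's lemma, $0<u<m$ in $D$ and $u_z>0$ on $\Gamma\cup\Sigma$. Hence $u_z>0$ in $\overline D$. We write
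\[
q\coloneqq|\nabla u|,\qquad\nu\coloneqq\nabla u/q.
\]
On $\Gamma$ the vector $\nu$ is the inner normal, and its vertical component is $\nu_z=(1+|\nabla w|^2)^{-1/2}$. On $\Sigma$ we have $q_z=u_{zz}=0$. Since $M$ has nonnegative Ricci curvature, Bochner's formula and the refined Kato inequality for harmonic functions give
\begin{equation}\label{kato}
q\Delta q\ge|D^2u|^2-|\nabla q|^2\ge\frac1n|\nabla q|^2 .
\end{equation}

\begin{lem}\label{elem}
If the wave is not flat and $d\coloneqq\min w$, then
\[
d<\frac{bh}{\beta}<\frac h2,\qquad d<d^\#,\qquad m\le(\max w)^b(h-\max w).
\]
In particular $h\ge h^\#$ and $h-w\ge mh^{-b}$.
\end{lem}

\begin{proof}
Let $\bar d\coloneqq\max w$ and $f(t)\coloneqq t^b(h-t)$. We have $u\le m(z-d)/(h-d)$ in $D$ and $u\ge m(z-\bar d)/(h-\bar d)$ in $\{\bar d<z<h\}$. Comparing derivatives at a crest and at a trough, and using Hopf's lemma at the former, we obtain $f(d)<m\le f(\bar d)$. Since $f$ decreases on $[bh/\beta,h]$, it follows that $d<bh/\beta$, that is, $d<b(h-d)$. Hence $d^\beta<bf(d)<bm$. Finally, $m\le\max f$ is equivalent to $h\ge h^\#$.
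\end{proof}

The gradient bound in the next lemma is the classical pressure estimate (see \cite{Sp}).

\begin{lem}\label{pressure}
We have $q\le z^b$ in $\overline D$. The function $V\coloneqq z^{-b}\partial_\nu(z^b-q)$ on $\Gamma$ satisfies
\begin{equation}\label{V}
0\le V=\frac{b\,\nu_z}{w}-\dv\frac{\nabla w}{\sqrt{1+|\nabla w|^2}},
\qquad\quad
\partial_\nu u_z+Vu_z=bz^{b-1}.
\end{equation}
If $K$ is a Killing field on an open subset of $M$, then over that set $\varphi\coloneqq Ku$ solves
\begin{equation}\label{jacobi}
\Delta\varphi=0\ \text{ in }D,\qquad\partial_\nu\varphi+V\varphi=0\ \text{ on }\Gamma,\qquad\varphi=0\ \text{ on }\Sigma .
\end{equation}
\end{lem}

\begin{proof}
The function $p\coloneqq z^b-q$ is superharmonic and vanishes on $\Gamma$. It cannot have a minimum on $\Sigma$, where $p_z>0$. Thus $p\ge0$ and $V\ge0$. From $\dv(q\nu)=0$ we get $\partial_\nu q=-q\dv\nu$, which is the formula for $V$.

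On $\Gamma$ we have $\nabla p=z^bV\nu=V\nabla u$. Therefore, for every vector $Y$,
\[
D^2u(\nu,Y)=Y\cdot\nabla q=bz^{b-1}Y_z-V\,Y\cdot\nabla u .
\]
We take $Y=\partial_z$ and $Y=K$, and recall that $\nabla_\nu K\cdot\nu=0$ and that $K$ commutes with $\Delta$.
\end{proof}

For planar Stokes waves, slope bounds were proved by Amick \cite{Am} and, with vorticity, by Strauss and Wheeler \cite{StW}. For constant $Q$, a local gradient bound for free boundary graphs was proved by De Silva and Jerison \cite{DJ2}. The estimate we need must be uniform as the crest approaches stagnation.

\begin{thm}[Universal slope bound]\label{slope}
Every regular wave on $M$ satisfies $|\nabla w|\le L$, where $L$ depends only on $N$ and $b$.
\end{thm}

\begin{proof}
\textbf{Step 1:} Let
\[
W\coloneqq zu_z-u,\qquad\LL\coloneqq\Delta-\frac2z\,\partial_z .
\]
Since $\Delta W=2u_{zz}$ and $W_z=zu_{zz}$, we have $\LL W=0$ in $D$ and $W_z=0$ on $\Sigma$. By \eqref{V},
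\begin{equation}\label{Wb}
W=z^\beta\nu_z,\qquad\partial_\nu W+VW=z^b(\nu_z^2+b-1)\qquad\text{on }\Gamma .
\end{equation}
In particular $W>0$ in $\overline D$, by the maximum principle and Hopf's lemma.

\noindent\textbf{Step 2:} We construct a lower barrier for $W$. Set $\alpha\coloneqq1-\frac1{2n}$, $\tau\coloneqq q/z^b\in(0,1]$, $s\coloneqq u/z^\beta\ge0$, and
\[
S\coloneqq z^\beta\big(\tau^\alpha+e^{-\Lambda s}-2+\alpha\big).
\]
We claim that if $\Lambda=\Lambda(N,b)\ge1$ is large, then
\begin{equation}\label{Ssub}
\LL S>0\ \text{ in }D\cap\{S>0\},\qquad S_z<0\ \text{ on }\Sigma\cap\{S>0\}.
\end{equation}
Where $S>0$, both $\tau^\alpha$ and $e^{-\Lambda s}$ exceed $1-\alpha=\frac1{2n}$. Hence
\begin{equation}\label{range}
\tau\ge\tau_0\coloneqq(2n)^{-1/\alpha},\qquad s\le\Lambda^{-1}\log(2n).
\end{equation}
Let $\sigma\coloneqq\beta-\alpha b$, so that $z^\beta\tau^\alpha=z^\sigma q^\alpha$. By \eqref{kato}, $\Delta q^\alpha\ge\frac{\alpha}{2n}q^{\alpha-2}|\nabla q|^2$. Young's inequality then yields
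\[
\LL(z^\sigma q^\alpha)=z^\sigma\Delta q^\alpha+2(\sigma-1)\alpha z^{\sigma-1}q^{\alpha-1}q_z+\sigma(\sigma-3)z^{\sigma-2}q^\alpha\ge-Cz^{\sigma-2}q^\alpha\ge-Cz^{b-1}.
\]
Next,
\[
z\nabla s=z^{-b}\nabla u-\beta s\,\partial_z,\qquad z^2\Delta s=-2\beta z^{-b}u_z+\beta(\beta+1)s .
\]
By \eqref{range}, for $\Lambda$ large we have $\tau-\beta s\ge\tau_0/2$. Thus $\tau_0/2\le z|\nabla s|\le C$ and $z^2|\Delta s|\le C$, with $C$ independent of $\Lambda$. Since $\LL z^\beta=\beta(\beta-3)z^{b-1}$ and
\[
\LL(z^\beta e^{-\Lambda s})=z^{b-1}e^{-\Lambda s}\big(\Lambda^2z^2|\nabla s|^2-\Lambda z^2\Delta s-2b\Lambda zs_z+\beta(\beta-3)\big),
\]
we conclude that
\[
z^{1-b}\LL S\ge\frac{\tau_0^2}{8n}\Lambda^2-C\Lambda-C\qquad\text{in }\{S>0\}.
\]
On $\Sigma\cap\{S>0\}$, where $q_z=0$ and $u_z=q$, we have
\[
z^{-b}S_z=\sigma\tau^\alpha+\beta(e^{-\Lambda s}-2+\alpha)-\Lambda e^{-\Lambda s}(\tau-\beta s)\le2-\frac{\tau_0}{4n}\Lambda .
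\]
This proves \eqref{Ssub}. On $\Gamma$ we have $\tau=1$, $s=0$, $\partial_\nu\tau=-V$ and $\partial_\nu s=1/z$, so that
\begin{equation}\label{Sb}
S=\alpha z^\beta,\qquad\partial_\nu S+VS=z^b(\alpha\beta\nu_z-\Lambda)\qquad\text{on }\Gamma .
\end{equation}

\noindent\textbf{Step 3:} Let $\kappa>0$ be the largest number such that $W\ge\kappa S$ in $\overline D$. Equality holds at some point $x_0$, and $S(x_0)>0$. By Step 1 and \eqref{Ssub}, the point $x_0$ lies neither in $D$ nor on $\Sigma$. Hence $x_0\in\Gamma$ and $\nu_z(x_0)=\kappa\alpha$. When we subtract \eqref{Sb} from \eqref{Wb} at $x_0$, the terms containing $V$ cancel, and we obtain
\[
0\le z^{-b}\partial_\nu(W-\kappa S)=\kappa\Lambda-(1-b)-b\nu_z^2 .
\]
Therefore $\kappa\ge(1-b)/\Lambda$. On $\Gamma$, the inequality $W\ge\kappa S$ now gives $\nu_z\ge\alpha(1-b)/\Lambda$.
\end{proof}

\begin{lem}\label{smooth}
Let $x_0=(x_0',z_0)\in\Gamma$ and $r\coloneqq\min\{z_0,h-z_0,\la\}$. Then, for every $j\ge1$,
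\[
|\nabla^jw(x_0')|\le C_jr^{1-j},\qquad|\nabla^ju|\le C_jz_0^br^{1-j}\ \text{ in }D\cap B_{cr}(x_0),
\]
where $C_j$ depends only on $N$, $b$ and $j$.
\end{lem}

\begin{proof}
In normal coordinates at $x_0$, let $v(y)\coloneqq u(x_0+ry)/(rz_0^b)$ for $|y|<1/4$. These functions are uniformly Lipschitz by Lemma \ref{pressure}, and their free boundaries are uniformly Lipschitz graphs by Theorem \ref{slope}. They solve the one-phase problem with $Q=(1+ry_N/z_0)^b$. Both $Q$ and the rescaled metric range over precompact subsets of $C^\infty$.

We claim that, given $s_0>0$, there is $s_1>0$ such that every such $v$ satisfies the flatness assumption of Theorem \ref{desilva}$(i)$, after a rotation, at some scale $s\in[s_1,s_0]$. Otherwise there is a sequence $v_i$ for which it fails at all scales in $[1/i,s_0]$. We may assume that the functions, the graphs and the coefficients converge uniformly. The measure $\Delta v_i$ is $Q_i$ times the surface measure of the free boundary. Hence the limit $v_\infty$ does not vanish identically in any neighborhood of $0$, and so near $0$ it is positive exactly above the limiting graph. It is a viscosity solution, being a uniform limit of solutions whose free boundaries converge. By Theorem \ref{desilva}$(ii)$ its free boundary is $C^{1,\alpha}$ near $0$, so $v_\infty$ is $\bar\e/2$-flat at some scale $s\le s_0$. Then $v_i$ is $\bar\e$-flat at that scale for large $i$, a contradiction.

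Choosing $s_0$ small, we obtain from Theorem \ref{desilva}$(i)$ a uniform $C^{1,\alpha}$ estimate in a ball of fixed radius. The higher estimates follow by the hodograph method.
\end{proof}

\section{Properties of monotone waves}\label{monsec}

Let $a\coloneqq\la/2$ and $k\coloneqq2\pi/\la$. On the torus we use coordinates $x'\in[-a,a]^n$, and call a function \emph{symmetric} if it is invariant under permutations and sign changes of the variables. On the sphere we use normal coordinates $|x'|\le a$ at a pole, and call a function \emph{symmetric} if it depends only on $|x'|$. We fix a Killing field $K$, two functions $e,\xi$, and a number $k_1$ as follows:
\[
\begin{array}{lllll}
\text{torus:}&K=\partial_1,&e=-\sum_i\cos kx_i,&\xi=\sin kx_1,&k_1=k;\\[3pt]
\text{sphere:}&K|x'|=x_1/|x'|,&e=-\cos k|x'|,&\xi=(x_1/|x'|)\sin k|x'|,&k_1=\sqrt n\,k.
\end{array}
\]
On the sphere, $K$ generates the rotation which moves the pole along the $x_1$-axis. In both cases $Ke=k\xi$, the number $k_1^2$ is the first nonzero eigenvalue of $-\Delta_M$, and $e$ spans the corresponding symmetric eigenfunctions. A symmetric function $v$ with $Kv=0$ is constant.

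Let $M_+\coloneqq\{\xi>0\}$ and $D_+\coloneqq D\cap(M_+\times\RR)$. The boundary of $M_+$ is the fixed set of the reflection $x_1\mapsto-x_1$, and $\nabla\xi\ne0$ on it. If $v$ is symmetric, then $Kv$ is odd under this reflection. It follows that $v\mapsto Kv/\xi$ is a bounded linear map from the symmetric $C^2$ functions to $C(M)$.

A symmetric regular wave is called \emph{monotone} if $Kw/\xi>0$ on $M$. This is an open condition in $C^2$, and it implies that $w(0)=\min w$. The next lemma adapts the nodal analysis of Constantin and Strauss \cite{CS}. Its second part is the familiar principle that a positive Jacobi field implies stability (see \cite{FS}).

\begin{lem}\label{nodal}
A non-flat symmetric regular wave with $Kw\ge0$ in $M_+$ is monotone. Moreover, for every Lipschitz function $\zeta$ on $\overline{D_+}$ which vanishes on $\Sigma$ and over $\partial M_+$,
\begin{equation}\label{stab}
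\Q(\zeta)\coloneqq\int_{D_+}|\nabla\zeta|^2\,dx-\int_{\Gamma\cap\partial D_+}V\zeta^2\,d\HH^n\ge0 .
\end{equation}
\end{lem}

\begin{proof}
The function $\varphi\coloneqq-Ku$ solves \eqref{jacobi}, is odd, and equals $u_zKw\not\equiv0$ on $\Gamma$. Hence $\varphi>0$ in $D_+$. Write $\varphi=\xi\psi$, where $\psi\ge0$ is smooth in $\overline D$. Since $\partial_\nu\xi$ is odd, the coefficient in
\[
\partial_\nu\psi+\big(V+\partial_\nu\xi/\xi\big)\psi=0\qquad\text{on }\Gamma
\]
is smooth. Suppose that $\psi(x_0)=0$ for some $x_0\in\Gamma$. The tangential derivatives of $\psi$ vanish at $x_0$ because it is a minimum point, and so does the normal derivative by the boundary condition. If $\xi(x_0)\ne0$, this contradicts Hopf's lemma. If $\xi(x_0)=0$, then $\varphi$ vanishes at $x_0$ together with its first and second derivatives. This contradicts Lemma \ref{serrin}, since $\Gamma$ meets $\{\xi=0\}$ orthogonally by symmetry. Thus $Kw/\xi=\psi/u_z>0$.

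If $\zeta$ vanishes near $\Sigma$ and near $\{\xi=0\}$, integration by parts and \eqref{jacobi} give $\Q(\zeta)=\int_{D_+}\varphi^2|\nabla(\zeta/\varphi)|^2\,dx\ge0$. In general, we apply this to $(|\zeta|-\e)_+$ and let $\e\to0^+$.
\end{proof}

Rotations are not symmetries of the torus. Nevertheless, the derivatives of $u$ along two of them have a sign.

\begin{prop}[Rotational monotonicity]\label{rot}
Let $M$ be the torus, with $n\ge2$. For a monotone wave, let $\varphi_i\coloneqq-\partial_iu$. Then in $\overline D\cap\{0\le x_2\le x_1\le a\}$ we have $\varphi_1,\varphi_2\ge0$ and
\begin{equation}\label{roteq}
x_1\varphi_2\ge x_2\varphi_1,\qquad(a-x_2)\varphi_1\ge(a-x_1)\varphi_2 .
\end{equation}
\end{prop}

\begin{proof}
The signs of $\varphi_1$ and $\varphi_2$ follow from the previous proof and from symmetry. Let $E\coloneqq D\cap\{0<x_2<x_1<a\}$, and let $R$ be either $x_1\varphi_2-x_2\varphi_1$ or $(a-x_2)\varphi_1-(a-x_1)\varphi_2$. By Lemma \ref{pressure}, $R$ solves \eqref{jacobi} in $E$.

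We have $\varphi_2=0$ on $\{x_2=0\}$, $\varphi_1=0$ on $\{x_1=a\}$, and $\varphi_1=\varphi_2$ on $\{x_1=x_2\}$. On these three faces, therefore, $R$ takes the values $0,\,a\varphi_2,\,0$ in the first case and $a\varphi_1,\,0,\,0$ in the second. Hence $\zeta\coloneqq\max\{-R,0\}\chi_E$ is admissible in \eqref{stab}. Testing \eqref{jacobi} with $\zeta$ shows that $\Q(\zeta)=0$. So $\zeta$ minimizes $\Q$, and it is harmonic in the connected set $D_+$. Since it vanishes in the open subset $D_+\setminus\overline E$, it vanishes identically.
\end{proof}

\begin{thm}[Non-degeneracy]\label{nondeg}
Every monotone wave satisfies
\begin{equation}\label{lower}
w(x')\ge c\min\{|x'|,h\}\ \text{ on }M,\qquad h\min\{h,\la\}^b\le Cm .
\end{equation}
\end{thm}

\begin{proof}
Let $\ell\coloneqq\min\{h,\la\}$ and $\one\coloneqq(1,\dots,1)\in\RR^n$. In $\{|x'|\le\la/4\}$ the metric is uniformly comparable to the Euclidean one.

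\noindent\textbf{Step 1:} We show that $w(t\one)\ge ct$ for $0<t\le t_0\coloneqq\ell/(4\sqrt n(1+L))$. In the cube $(0,t)^n\subset M_+$ we have $w\le w(t\one)$ by monotonicity, and $w+t<h$ by Lemma \ref{elem} and Theorem \ref{slope}. Choose $\chi\in C_c^\infty((0,t)^n)$ with $0\le\chi\le1$, $|\nabla\chi|\le C/t$ and $\int\chi^2\ge ct^n$. We apply \eqref{stab} to
\[
\zeta(x',z)\coloneqq\chi(x')\Big(1-\frac{z-w(x')}{t}\Big)_+ .
\]
Using first that $V\ge0$ and then the formula for $V$ in \eqref{V}, we find
\[
Ct^{n-1}\ge\int_\Gamma V\chi^2\,d\HH^n\ge\int_MV\chi^2\,dx'
=\int_M\Big(\frac{b\nu_z\chi^2}{w}+\frac{2\chi\nabla\chi\cdot\nabla w}{\sqrt{1+|\nabla w|^2}}\Big)dx'\ge\frac{ct^n}{w(t\one)}-Ct^{n-1},
\]
which proves the claim.

\noindent\textbf{Step 2:} We show that $w(x')\ge w\big(\frac{|x'|}{2n}\one\big)$. This is clear on the sphere and for $n=1$. On the torus we may assume that $x'\in[0,a]^n$. Define $t\in[0,a]$ by $n(a-t)^2=\sum_i(a-x_i)^2$. If $x'\ne t\one$, there are indices with $x_i>t>x_j$. We move $x'$ according to
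\[
\dot x_i=-(a-x_j),\qquad\dot x_j=a-x_i
\]
until one of these two coordinates equals $t$. This motion preserves $\sum_i(a-x_i)^2$. It does not increase $w$, by the second inequality in \eqref{roteq} and the relation $\varphi_i=u_z\partial_iw$ on $\Gamma$. After at most $n$ such moves we reach $t\one$, so that $w(x')\ge w(t\one)$. The claim follows because
\[
2at\ge a^2-(a-t)^2=\frac1n\sum_ix_i(2a-x_i)\ge\frac an|x'| .
\]
Since $t\mapsto w(t\one)$ is nondecreasing, Step 1 now gives $w(x')\ge c\min\{|x'|,\ell\}$. As $|x'|\le\sqrt n\,\la/2$, this is the first inequality in \eqref{lower}.

\noindent\textbf{Step 3:} For $\chi\in C^\infty(M)$, Green's formula for $u$ and $(h-z)\chi$ reads
\[
\int_\Gamma z^b(h-z)\chi\,d\HH^n=m\int_M\chi\,dx'+\int_Du\,(h-z)\Delta\chi\,dx .
\]
If $h>\la$, we take $\chi\equiv1$. If $h\le\la$, we take $0\le\chi\le1$ supported in $\{|x'|<h/4\}$, equal to one in $\{|x'|<h/8\}$, and with $|\Delta\chi|\le C/h^2$. In both cases the right-hand side is at most $Cm\ell^n$. Let $\e\coloneqq1/(8+8L)$. In the annulus $\{\e\ell/2<|x'|<\e\ell\}$ we have $\chi=1$ and $c\ell\le w\le5h/8$. Hence the left-hand side is at least $c\,\ell^{n+b}h$, and the proof is complete.
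\end{proof}

\section{Existence of waves}\label{exsec}

Consider the function
\[
\sigma_\kappa(\delta)\coloneqq\kappa\coth(\kappa m\delta^{-b})-\frac b\delta,\qquad\kappa,\delta>0 .
\]
It is strictly increasing in $\kappa$. As a function of $\delta$ it has positive derivative and maps $(0,\infty)$ onto $\RR$. Let $d_M$ be the zero of $\sigma_{k_1}$; on the torus $d_M=d_\la$. Since $\sigma_\kappa(\delta)\to\delta^b/m-b/\delta$ as $\kappa\to0$,
\begin{equation}\label{dlim}
d_M\to d^\#\qquad\text{as }\la\to\infty .
\end{equation}

\begin{thm}\label{branch}
Given $m$ and $M$, there is a set of regular waves, connected in the topology of $\RR\times C^{2,1/2}(M)$ for $(h,w)$, which consists of the flat wave $w\equiv d_M$ and of monotone waves, and on which $w(0)$ takes every value in $(0,d_M]$.
\end{thm}

\begin{proof}
\textbf{Step 1:} Let $X_0$ be the space of symmetric functions in $C^{2,1/2}(M)$ with zero mean, let $X\coloneqq X_0\times\RR$, and let $Y$ be the space of symmetric functions in $C^{1,1/2}(M)$. For $\delta>0$ and $y=(v,\mu)\in X$, set
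\[
w\coloneqq\delta+v,\qquad h\coloneqq\delta+m\delta^{-b}+\mu .
\]
Let $\mathcal O$ be the set of those $(\delta,y)$ for which $0<w<h$. On $\mathcal O$ we define
\[
\F(\delta,y)\coloneqq|\nabla u|(\cdot,w(\cdot))-w^b,
\]
where $u$ is harmonic in $D$, $u=0$ on $\Gamma$, and $u=m$ on $\Sigma$. The change of variables $z=w+(h-w)t$, $0<t<1$, together with Schauder theory, shows that $\F\colon\mathcal O\to Y$ is smooth. Its zeros are the symmetric regular waves, and they are analytic. A zero is flat if and only if $y=0$.

At a zero, let $\dot u$ be the harmonic function which equals $-u_z\dot v$ on $\Gamma$ and vanishes on $\Sigma$. By \eqref{V} and the identity $q_z=\partial_\nu u_z$,
\[
D_v\F\,\dot v=\partial_\nu\dot u+(q_z-bz^{b-1})\dot v=\partial_\nu\dot u+V\dot u .
\]
The map $\dot v\mapsto\partial_\nu\dot u$ is an isomorphism from the symmetric $C^{2,1/2}$ functions onto $Y$, and the other term is compact. Restricting to $X_0$ lowers the index by one, and the variable $\mu$ raises it by one. So $D_y\F$ is Fredholm of index zero.

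\noindent\textbf{Step 2:} Let $A_\delta\coloneqq D_y\F(\delta,0)$. If $v\in X_0$ and $-\Delta_Mv=\kappa^2v$, separation of variables gives
\begin{equation}\label{symbol}
A_\delta(v,\mu)=\delta^b\sigma_\kappa(\delta)\,v-m^{-1}\delta^{2b}\mu .
\end{equation}
Therefore the kernel of $A_{d_M}$ is spanned by $(e,0)$, and its range is $L^2$-orthogonal to $e$. Since $\sigma_{k_1}'(d_M)>0$, Theorem \ref{bif} applies at $P_0\coloneqq(d_M,0)$. Let $\mathcal C$ be the component of $\mathcal S$ through $P_0$.

\noindent\textbf{Step 3:} Let $\iota$ be the translation by $a\one$ on the torus, or the antipodal map on the sphere. Composition with $\iota$ preserves symmetric waves and exchanges the conditions $Kw/\xi>0$ and $Kw/\xi<0$. Let $\mathcal A\subset\mathcal S$ consist of $P_0$ and of the points at which one of these conditions holds on all of $M$. We claim that $\mathcal C\subset\mathcal A$.

The set $\mathcal A$ is open in $\mathcal S$. At $P_0$ this follows from Theorem \ref{bif}$(i)$ and from $Ke/\xi=k$. To see that $\mathcal A$ is closed, let $(\delta_j,y_j)\in\mathcal A\setminus\{P_0\}$ converge to $(\delta,y)\in\mathcal S$. Passing to a subsequence and using $\iota$, we may assume that these waves are monotone. If $y\ne0$, the limit is monotone by Lemma \ref{nodal}.

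If $y=0$, then $A_\delta(y_j/\|y_j\|)\to0$. Since $A_\delta$ is Fredholm, a subsequence of $y_j/\|y_j\|$ converges to a nonzero element $(v,\mu)$ of its kernel. By \eqref{symbol}, $\mu=0$ and $-\Delta_Mv=\kappa^2v$, where $\sigma_\kappa(\delta)=0$. The eigenfunction $Kv$ is odd, nonzero, and nonnegative in $M_+$. It is therefore not orthogonal to the eigenfunction $\xi$. Hence $\kappa=k_1$ and $\delta=d_M$, which proves the claim.

\noindent\textbf{Step 4:} By Step 3, the only flat wave in $\mathcal C$ is $P_0$. Hence $\mathcal C$ is not compact. By Theorem \ref{nondeg}, $h$ is bounded on $\mathcal C$, and so $h-w$ is bounded away from zero by Lemma \ref{elem}. If $\min w$ were also bounded away from zero, Lemma \ref{smooth} would bound $w$ in $C^3(M)$, and $\mathcal C$, which is closed in $\mathcal O$, would be compact. Therefore the continuous function $\min w$ has infimum zero on $\mathcal C$, and it takes every value in $(0,d_M]$.

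It remains to replace $w$ by $w\circ\iota$ wherever $Kw/\xi<0$. This defines a continuous map on $\mathcal C$, and its image is the required set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{periodic}]
Let $M$ be the torus. For $d>0$ the result follows from Theorems \ref{branch}, \ref{slope} and \ref{nondeg}, together with Lemmas \ref{elem} and \ref{pressure}.

For $d=0$, take waves $(h_j,w_j,u_j)$ from Theorem \ref{branch} with $w_j(0)\to0$. The numbers $h_j\ge h^\#$ are bounded, $h_j-w_j\ge mh_j^{-b}$, and $w_j,u_j$ are uniformly Lipschitz. A subsequence converges to a limit $(h,w,u)$ which satisfies $(i)$, $(ii)$ and $w(0)=0$. By $(ii)$, $w$ vanishes exactly on $\la\ZZ^n$. Away from these points the convergence is smooth by Lemma \ref{smooth}, so that \eqref{pb} holds there and $\Gamma$ is analytic. The bound $|\nabla u|\le z^b$ shows that $u\in C^1(\overline D)$ and that \eqref{pb} holds at the stagnation points as well.

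The upper bound in $(iii)$ comes from \eqref{lower}. The lower bound follows from $m\le(\max w)^bh$ and $\max w\le\min\{h,L\sqrt n\,\la/2\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{solitary}, except for \eqref{asym}]
\textbf{Step 1:} Let $0\le d<d^\#$. Take spheres $M_j$ (circles if $n=1$) with $\la_j\to\infty$. By \eqref{dlim} and Theorem \ref{branch}, there are monotone waves on $M_j$ with $w_j(0)\to d$. By \eqref{lower}, $h^\#\le h_j\le Cm^{1/\beta}$ for large $j$. In normal coordinates the metrics converge locally smoothly to the Euclidean one. As in the previous proof, a subsequence converges to a wave on $\RR^n$. This wave has $w(0)=d$, and $w$ is radial and nondecreasing. It satisfies the stated bounds on $h$, $\nabla w$ and $w$, the bound $w_\infty\le h-mh^{-b}$, and the estimates of Lemma \ref{smooth}. Since the convergence is smooth for $x'\ne0$, it also satisfies \eqref{stab} for all Lipschitz functions $\zeta$ with compact support in $\{x_1>0,\ z<h\}$.

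\noindent\textbf{Step 2:} We show that the limit is not flat. As $s\to\infty$, the functions $w(x_1+s,x_2,\dots,x_n)$ converge locally smoothly to $w_\infty$. Any limit of the corresponding translates of $u$ is a bounded harmonic function in a slab with constant boundary values, and so it is linear. Thus $w_\infty^b(h-w_\infty)=m$. Passing to the limit in \eqref{stab}, we obtain
\[
\int_{\{w_\infty<z<h\}}|\nabla\zeta|^2\,dx\ge\frac b{w_\infty}\int_{\{z=w_\infty\}}\zeta^2\,dx'
\]
for every Lipschitz $\zeta$ with compact support in $\{z<h\}$ and, by truncation, for every Lipschitz $\zeta$ with compact support which vanishes on $\Sigma$. We take $\zeta=(h-z)\chi(\e x')$ and let $\e\to0^+$. This gives $w_\infty\ge b(h-w_\infty)=bmw_\infty^{-b}$. Hence $w_\infty\ge d^\#>d$, and the wave is a solitary wave.

\noindent\textbf{Step 3:} Conversely, consider an axisymmetric solitary wave with $w(0)=d>0$. The maximum principle holds for bounded harmonic functions in subdomains of a slab. The comparison at the crest in Lemma \ref{elem} therefore gives $f(d)<m=f(w_\infty)$. Since $d<w_\infty$, the argument in that lemma shows that $d<d^\#$.
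\end{proof}

\section{The shape of the crest}\label{crestsec}

\subsection{Blow-up limits}

Let $(h,w,u)$ be one of the two highest waves constructed in Section \ref{exsec}. Near the origin, $c|x'|\le w\le L|x'|$ and $|\nabla u|\le z^b$. Consider the rescalings
\[
u_r(x)\coloneqq r^{-\beta}u(rx),\qquad w_r(x')\coloneqq r^{-1}w(rx').
\]
By Lemma \ref{smooth}, every sequence $r\to0^+$ has a subsequence along which $(u_r,w_r)$ converges to a pair $(U,\Phi)$. The convergence is locally uniform, and it is smooth up to the free boundary away from the origin. We have $c|x'|\le\Phi\le L|x'|$. Writing $D_0\coloneqq\{z>\Phi(x')\}$, we also have
\begin{equation}\label{conepb}
U>0,\quad\Delta U=0,\quad|\nabla U|\le z^b\ \text{ in }D_0,\qquad U=0,\quad|\nabla U|=z^b\ \text{ on }\partial D_0\setminus\{0\}.
\end{equation}

For a vector field $Z\in C_c^1(\{z<h\};\RR^N)$, the field $(|\nabla u|^2+z^{2b})Z-2(Z\cdot\nabla u)\nabla u$ is bounded and tangent to $\Gamma$. We apply the divergence theorem outside small balls around the stagnation points and obtain
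\begin{equation}\label{inner}
\int_D\Big(|\nabla u|^2\dv Z-2\nabla u\cdot DZ\,\nabla u+\dv(z^{2b}Z)\Big)dx=0 .
\end{equation}
Thus $u$ is a critical point of $\J_h$ with respect to domain variations. The same identity holds for $U$ in $D_0$, with $Z\in C_c^1(\RR^N;\RR^N)$.

The next lemma uses the monotonicity formula of Weiss \cite{We}, in the form given in \cite{VW} for $b=1/2$.

\begin{lem}\label{hom}
The function $U$ is homogeneous of degree $\beta$, and $\Phi$ is homogeneous of degree one.
\end{lem}

\begin{proof}
For small $r$ let
\[
\mathcal W(r)\coloneqq r^{-N-2b}\int_{D\cap B_r}\big(|\nabla u|^2+z^{2b}\big)\,dx-\beta r^{-N-2b-1}\int_{\partial B_r}u^2\,d\HH^n .
\]
Approximating $Z=x\chi_{B_r}$ in \eqref{inner}, we find
\[
\int_{D\cap B_r}\big((N-2)|\nabla u|^2+(N+2b)z^{2b}\big)\,dx=r\int_{D\cap\partial B_r}\big(|\nabla u|^2+z^{2b}-2(\partial_ru)^2\big)\,d\HH^n .
\]
Together with $\int_{B_r}|\nabla u|^2\,dx=\int_{\partial B_r}u\,\partial_ru\,d\HH^n$, this yields
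\[
\mathcal W'(r)=2r^{-N-2\beta}\int_{\partial B_r}(x\cdot\nabla u-\beta u)^2\,d\HH^n .
\]
Since $|\nabla u|\le z^b$, the function $\mathcal W$ is bounded. Hence $|x|^{-N-2\beta}(x\cdot\nabla u-\beta u)^2$ is integrable near the origin. Its integral is invariant under the rescaling, so $x\cdot\nabla U=\beta U$. In particular $D_0=\{U>0\}$ is a cone.
\end{proof}

\begin{lem}\label{ident}
If every blow-up limit $U$ is invariant under rotations of $x'$ (even in $x'$, if $n=1$), then \eqref{asym} holds.
\end{lem}

\begin{proof}
By Lemma \ref{hom}, $D_0$ is a circular cone, and in this cone $U$ is a positive multiple of $|x|^\beta G(\omega)$. By \eqref{conepb}, the half-aperture is the first zero of $G$ and the multiple is the one in \eqref{cone}. Thus all subsequences have the same limit $U=U_*$, $\Phi=|x'|\cot\omega_0$. The second statement in \eqref{asym} is the $C^1$ convergence of $w_r$ on $\{|x'|=1\}$.
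\end{proof}

This completes the proof of Theorem \ref{solitary}, and proves Theorem \ref{crest} for $N=2$.

\subsection{Rigidity of monotone cones}

We begin with the angular profile of the deformation that we shall use.

\begin{lem}\label{glem}
There is $g\in C^2([0,\pi/4])$ such that $g(0)=g(\pi/4)=0$ and
\[
g>0,\qquad-g''-g>8\,\big(g+(g')_+\big)\qquad\text{in }(0,\pi/4).
\]
\end{lem}

\begin{proof}
Let $y$ solve $y''+9y+8(y')_+=0$ with $y(0)=0$ and $y'(0)=1$. As long as $y>0$, the quotient $p\coloneqq y'/y$ satisfies $p'=-(p^2+8p_++9)$. For $p\ge0$ we have $p^2+8p+9\le\frac76(p+3)^2$. Hence the first positive zero of $y$ is
\[
\theta_1=\int_{-\infty}^\infty\frac{dp}{p^2+8p_++9}\ge\frac\pi6+\frac27>\frac\pi4 .
\]
Let $\mu\coloneqq4\theta_1/\pi>1$ and $g(\theta)\coloneqq y(\mu\theta)$. Then $-g''=9\mu^2g+8\mu(g')_+>9g+8(g')_+$.
\end{proof}

\begin{thm}[Rigidity]\label{rigid}
Let $N\ge3$ and $N+2b\le9$. Let $\Phi$ be homogeneous of degree one, and positive and smooth away from the origin. Let $U$ be a solution of \eqref{conepb} which is homogeneous of degree $\beta$. Assume that $U$ is even in $x_2$ and invariant under the exchange of $x_1$ and $x_2$, and that $\varphi_i\coloneqq-\partial_iU$ satisfy
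\begin{equation}\label{signs}
\varphi_1\ge\varphi_2\ge0,\qquad x_1\varphi_2\ge x_2\varphi_1\qquad\text{in }E\coloneqq D_0\cap\{0<x_2<x_1\}.
\end{equation}
Then $U$ is invariant under rotations of the $(x_1,x_2)$-plane.
\end{thm}

\begin{proof}
Let $(\rho,\theta)$ be polar coordinates in the $(x_1,x_2)$-plane, with unit vectors $e_\rho,e_\theta$. Let $\gamma(x)\coloneqq e^{-|x|^2/2}$, where $|x|$ is the norm in $\RR^N$. Set
\[
P\coloneqq-\partial_\rho U=\varphi_1\cos\theta+\varphi_2\sin\theta,\qquad T\coloneqq-\rho^{-1}\partial_\theta U=\varphi_2\cos\theta-\varphi_1\sin\theta .
\]
By \eqref{signs},
\begin{equation}\label{PT}
0\le T\le P\qquad\text{in }E .
\end{equation}
We must prove that $T=0$.

\noindent\textbf{Step 1:} Extend the function $g$ of Lemma \ref{glem} so that it is odd and $\pi/2$-periodic. The extension is of class $C^{1,1}$. Define
\[
\Psi\coloneqq\rho\,g(\theta)\,\gamma,\qquad Z\coloneqq(-\partial_2\Psi,\partial_1\Psi,0,\dots,0).
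\]
Then $Z$ is horizontal and divergence free, and
\[
Z=\gamma X,\qquad X\coloneqq-g'(\theta)\,e_\rho+(1-\rho^2)g(\theta)\,e_\theta .
\]
The first derivatives of $\Psi$ are bounded, and its second derivatives are bounded by a constant multiple of $\rho^{-1}(1+|x|)^4\gamma$. So $\Psi$ is a limit of functions in $C_c^\infty(\RR^N)$ in the space $W^{2,1}$ with weight $1+|x|^{2b}$. Consequently \eqref{inner} holds for $U$ and $Z$, and it reduces to $\int_{D_0}\nabla U\cdot DZ\,\nabla U\,dx=0$.

Since $x\cdot\nabla U=\beta U$, we have
\[
\nabla U\cdot DZ\,\nabla U=\gamma\,\nabla U\cdot DX\,\nabla U-\frac\beta2\,Z\cdot\nabla(U^2).
\]
The last term integrates to zero, because $\dv Z=0$ and $U=0$ on $\partial D_0$. Therefore
\begin{equation}\label{gauss}
\int_{D_0}\nabla U\cdot DX\,\nabla U\;\gamma\,dx=0 .
\end{equation}

\noindent\textbf{Step 2:} For a field $X=Ae_\rho+Be_\theta$ which depends only on $(\rho,\theta)$,
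\[
\nabla U\cdot DX\,\nabla U=A_\rho P^2+\Big(B_\rho+\frac{A_\theta-B}{\rho}\Big)PT+\frac{B_\theta+A}{\rho}\,T^2 .
\]
Our field was chosen so that $A_\rho=0$, which removes the term in $P^2$. What remains is
\[
\nabla U\cdot DX\,\nabla U=\frac{-g''-g}{\rho}\,PT-\rho\,\big(gPT+g'T^2\big).
\]
Under each of the reflections $\theta\mapsto-\theta$ and $\theta\mapsto\pi/2-\theta$, the functions $g,g'',T$ are odd and $g',P$ are even. So the eight sectors of opening $\pi/4$ contribute equally to \eqref{gauss}. Using \eqref{PT}, we obtain
\begin{equation}\label{key}
\int_E(-g''-g)\frac{PT}{\rho}\,\gamma\,dx=\int_E\rho\,\big(gPT+g'T^2\big)\gamma\,dx\le\int_E|x|^2H\gamma\,dx,
\end{equation}
where $H\coloneqq\big(g+(g')_+\big)PT/\rho\ge0$.

\noindent\textbf{Step 3:} The function $H$ is locally integrable and homogeneous of degree $2b-1$, and $E$ is a cone. Integrating by parts along rays, we get
\[
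\int_E|x|^2H\gamma\,dx=(N+2b-1)\int_EH\gamma\,dx\le8\int_EH\gamma\,dx .
\]
Hence \eqref{key} becomes
\[
\int_E\Big(-g''-g-8\big(g+(g')_+\big)\Big)\frac{PT}{\rho}\,\gamma\,dx\le0 .
\]
The expression in parentheses is positive by Lemma \ref{glem}. It follows that $PT=0$ in $E$, and so $T=0$ in $E$ by \eqref{PT}. By symmetry $\partial_\theta U=0$ in $D_0$. The extension of $U$ by zero is locally Lipschitz, and it is therefore independent of $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crest}]
Let $N\ge3$ and let $U$ be a blow-up limit of the periodic highest wave. It is homogeneous by Lemma \ref{hom}, and it is invariant under permutations and sign changes of $x_1,\dots,x_n$. The inequalities of Proposition \ref{rot} pass to the highest wave. They hold for $u_r$ with $a/r$ in place of $a$. Dividing the second inequality in \eqref{roteq} by $a/r$ and letting $r\to0^+$, we obtain \eqref{signs}. By Theorem \ref{rigid} and the symmetry under permutations, $U$ is invariant under rotations of every horizontal coordinate plane. These rotations generate $SO(n)$, and Lemma \ref{ident} concludes the proof.
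\end{proof}

\section{Comments}

The waves of Theorem \ref{periodic} solve \eqref{pb0} across the walls of the period cell, and by \eqref{inner} they are critical points of $\J_h$ with no constraint there. They are the solutions that motivate \cite{GL}. We do not claim that they can be obtained from the minimization problem considered in that paper.

Two restrictions remain. The assumption $b<1$ is needed in Step 3 of Theorem \ref{slope}, and we do not know whether the slope stays bounded along the continuum when $b\ge1$. The assumption $N+2b\le9$ is used only in Theorem \ref{rigid}, where $\rho^2$ is estimated by $|x|^2$. In higher dimensions the periodic highest wave still has isolated stagnation points, and by Lemma \ref{hom} every blow-up of its free boundary is a cone, smooth away from the vertex and contained between two fixed circular cones. We have not proved that this cone is circular.

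\begin{thebibliography}{99}
\small

\bibitem{AC} H. W. Alt and L. A. Caffarelli, Existence and regularity for a minimum problem with free boundary, \emph{J. Reine Angew. Math.} 325 (1981).

\bibitem{Am} C. J. Amick, Bounds for water waves, \emph{Arch. Ration. Mech. Anal.} 99 (1987).

\bibitem{AFT} C. J. Amick, L. E. Fraenkel and J. F. Toland, On the Stokes conjecture for the wave of extreme form, \emph{Acta Math.} 148 (1982).

\bibitem{AT} C. J. Amick and J. F. Toland, On solitary water-waves of finite amplitude, \emph{Arch. Ration. Mech. Anal.} 76 (1981).

\bibitem{AL} D. Arama and G. Leoni, On a variational approach for water waves, \emph{Comm. Partial Differential Equations} 37 (2012).

\bibitem{Ca} L. A. Caffarelli, A Harnack inequality approach to the regularity of free boundaries. I, \emph{Rev. Mat. Iberoam.} 3 (1987).

\bibitem{CS} A. Constantin and W. Strauss, Exact steady periodic water waves with vorticity, \emph{Comm. Pure Appl. Math.} 57 (2004).

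\bibitem{CR} M. G. Crandall and P. H. Rabinowitz, Bifurcation from simple eigenvalues, \emph{J. Funct. Anal.} 8 (1971).

\bibitem{DS} D. De Silva, Free boundary regularity for a problem with right hand side, \emph{Interfaces Free Bound.} 13 (2011).

\bibitem{DJ1} D. De Silva and D. Jerison, A singular energy minimizing free boundary, \emph{J. Reine Angew. Math.} 635 (2009).

\bibitem{DJ2} D. De Silva and D. Jerison, A gradient bound for free boundary graphs, \emph{Comm. Pure Appl. Math.} 64 (2011).

\bibitem{DPY} L. Du, Y. Pu and C. Yang, Nonexistence of cusp singularities for gravity waves of extreme form, arXiv:2611.11776.

\bibitem{FS} D. Fischer-Colbrie and R. Schoen, The structure of complete stable minimal surfaces in 3-manifolds of nonnegative scalar curvature, \emph{Comm. Pure Appl. Math.} 33 (1980).

\bibitem{GNN} B. Gidas, W.-M. Ni and L. Nirenberg, Symmetry and related properties via the maximum principle, \emph{Comm. Math. Phys.} 68 (1979).

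\bibitem{GL} G. Gravina and G. Leoni, On the existence of non-flat profiles for a Bernoulli free boundary problem, arXiv:1805.00601.

\bibitem{JS} D. Jerison and O. Savin, Some remarks on stability of cones for the one-phase free boundary problem, \emph{Geom. Funct. Anal.} 25 (2015).

\bibitem{KN} G. Keady and J. Norbury, On the existence theory for irrotational water waves, \emph{Math. Proc. Cambridge Philos. Soc.} 83 (1978).

\bibitem{KiN} D. Kinderlehrer and L. Nirenberg, Regularity in free boundary problems, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 4 (1977).

\bibitem{Kr} Yu. P. Krasovski\u{\i}, On the theory of steady-state waves of finite amplitude, \emph{Zh. Vychisl. Mat. Mat. Fiz.} 1 (1961).

\bibitem{KW} D. Kriventsov and G. S. Weiss, A min-max variational approach to the existence of gravity water waves, arXiv:2508.12159.

\bibitem{Mc} J. B. McLeod, The Stokes and Krasovskii conjectures for the wave of greatest height, \emph{Stud. Appl. Math.} 98 (1997).

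\bibitem{OAI} OpenAI, The critical dimension for one-phase Bernoulli minimizers, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{PR} J. Pejsachowicz and P. J. Rabier, Degree theory for $C^1$ Fredholm mappings of index $0$, \emph{J. Anal. Math.} 76 (1998).

\bibitem{Pl} P. I. Plotnikov, A proof of the Stokes conjecture in the theory of surface waves, \emph{Dinamika Sploshn. Sredy} 57 (1982).

\bibitem{Se} J. Serrin, A symmetry problem in potential theory, \emph{Arch. Ration. Mech. Anal.} 43 (1971).

\bibitem{SW} J. Shi and X. Wang, On global bifurcation for quasilinear elliptic systems on bounded domains, \emph{J. Differential Equations} 246 (2009).

\bibitem{Sp} E. R. Spielvogel, A variational principle for waves of infinite depth, \emph{Arch. Ration. Mech. Anal.} 39 (1970).

\bibitem{StW} W. A. Strauss and M. H. Wheeler, Bound on the slope of steady water waves with favorable vorticity, \emph{Arch. Ration. Mech. Anal.} 222 (2016).

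\bibitem{To} J. F. Toland, On the existence of a wave of greatest height and Stokes's conjecture, \emph{Proc. Roy. Soc. London Ser. A} 363 (1978).

\bibitem{VW} E. Varvaruca and G. S. Weiss, A geometric approach to generalized Stokes conjectures, \emph{Acta Math.} 206 (2011).

\bibitem{We} G. S. Weiss, Partial regularity for a minimum problem with free boundary, \emph{J. Geom. Anal.} 9 (1999).

\end{thebibliography}

\end{document}
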